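\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\CC{{\mathbb C}}
\def\I{{\mathcal I}}
\def\OO{{\mathcal O}}
\def\X{{\mathcal X}}
\def\eps{{\varepsilon}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}

\title{Gouv\^ea's slope distribution for noncongruence modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Frobenius slopes attached to cusp forms on an arbitrary finite index subgroup of $\SL_2(\ZZ)$ obey Gouv\^ea's distribution law as the weight grows, at all but finitely many primes. This follows from a formula, with polylogarithmic error, for the number of slopes below a given bound $\sigma\le k/(p+1)$ in the $k$-th symmetric power $L$-function of an elliptic curve over a function field. Our method compares the characteristic series of a Dwork operator with explicit binomial determinants and interpolates the quotient in the index of the coefficient. In the final section, we give examples and a conjecture for the remaining slopes.
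\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a subgroup of finite index in $\SL_2(\ZZ)$ and let $k\geq1$ be an integer, even if $-1\in\Gamma$. Scholl \cite{scholl} attached to the space of cusp forms $S_{k+2}(\Gamma)$ an $\ell$-adic representation of dimension $2\dim S_{k+2}(\Gamma)$, whose Frobenius polynomials govern the Atkin--Swinnerton-Dyer congruences. To define it, put $\Gamma'=\Gamma\cap\Gamma(3)$ and $G=\Gamma/\Gamma'$. Choose a number field $K$ over which the curve $X(\Gamma')$, its universal elliptic curve and the action of $G$ are defined, and take the $G$-invariants in the parabolic cohomology of $\Sym^k$. The \emph{slopes} at a prime of $K$ with residue field $\FF_q$ of characteristic $p$ are the $p$-adic valuations of the Frobenius eigenvalues, normalized so that $q$ has valuation $1$. For $\Gamma_0(N)$ they are the valuations of the roots of the polynomials $x^2-a_p(f)x+p^{k+1}$. In this case Gouv\^ea \cite{gouvea} predicted that the slopes, divided by $k+1$, become uniformly distributed in
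\begin{equation}\label{eq:support}
\Big[0,\frac1{p+1}\Big]\cup\Big[\frac p{p+1},1\Big].
\end{equation}

Progress on this prediction has come mainly through the ghost conjecture of Bergdall and Pollack \cite{bp}. For $p\geq11$, Liu, Truong, Xiao and Zhao \cite{ltxz} proved it for the forms with a fixed irreducible residual representation that is reducible and very generic at $p$. Non-generic cases are treated by L.~Wang \cite{lwang}. These arguments rest on the action of $\mathrm{GL}_2(\mathbb Q_p)$ and on two-dimensional Galois representations. Neither is available for a noncongruence subgroup, and we know of no earlier result on the distribution of slopes in that case. The main aim of this article is the following theorem.

\begin{thm}\label{thm:scholl}
Let $\Gamma\subseteq\SL_2(\ZZ)$ be any subgroup of finite index. At all but finitely many primes of $K$, the slopes divided by $k+1$ become uniformly distributed in \eqref{eq:support} as $k\to\infty$.
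\end{thm}

We deduce it from a statement in characteristic $p$. Let $p\geq5$, let $X/\FF_q$ be a smooth projective curve of genus $g$, and let $E$ be a non-isotrivial semistable elliptic curve over $\FF_q(X)$. We assume:
\begin{itemize}
\item[(H)] the map $j_E\colon X\to\mathbb P^1$ is separable and tamely ramified, and the Hasse invariant of $E$ has only simple zeros.
\end{itemize}
Let $w$ be the degree of the Hodge bundle $\omega$ and let $c$ be the number of geometric points of bad reduction, which we call cusps. Put
\[
R=2g-2+c-2w\geq0,\qquad A=(p+1)w+R .
\]
The $L$-function $L(\Sym^kE,t)$ is a polynomial of degree $d_k=(2w+R)(k+1)-c$. Its slopes lie in $[0,k+1]$ and are symmetric about $(k+1)/2$. Let $N_k(\sigma)$ be the number of slopes less than $\sigma$.

\begin{thm}\label{thm:main}
Assume \textup{(H)}. For $k\ge2$, uniformly in $0\le\sigma\le k/(p+1)$,
\[
N_k(\sigma)=A\sigma+O_E\big((\log k)^{88}\big).
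\]
\end{thm}

Modular curves have $R=0$, and then the theorem and the symmetry account for all but $O((\log k)^{88})$ slopes. For $R>0$ a positive proportion of the slopes lies between the two intervals \eqref{eq:support}, and we do not determine their distribution. The study of slopes for general families was proposed by Wan \cite{wan99}. For the complex arguments of Frobenius eigenvalues in growing weight, see Thorne \cite{thorne}.

Let us describe the proof. The slopes are those of a Dwork operator $U$ on forms with poles at finitely many points. Near each pole, $U$ is a matrix of binomial coefficients composed with a change of coordinate. We divide the $n$-th coefficient of $\det(1-tU)$ by the corresponding binomial determinant. To high precision, the quotient is a rational function of small degree in $n$ and one hypergeometric term. The functional equation determines its valuation at one value of $n$, far outside the range of interest. This prevents it from being very small at all $n$ in any long interval.

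Several ingredients have precedents. The quadratic lower bound for the Newton polygon goes back to Wan \cite{wan98}, and W.~Wang \cite{wwang} shows that in fixed weight it is sharp up to a linear error along a sequence. Buzzard and Calegari \cite{bc} used an explicit hypergeometric factorization of $U_2$. Localization at the poles is central in the work of Kramer-Miller and Upton \cite{kmu}, and duality is used to locate a point of the polygon in \cite{lwx}.

The article is organized in the following way. In Section~\ref{sec2} we construct $U$ and find its local form. Section~\ref{sec3} treats the binomial matrices, and Section~\ref{sec4} the coefficients of the characteristic series. Both theorems are proved in Section~\ref{sec5}. Section~\ref{sec6} contains examples and observations.

\section{Overconvergent forms and the operator $U$}\label{sec2}

Regarding $X$ as a curve over $\FF_p$ multiplies $w,c,R$ and all slope multiplicities by $[\FF_q:\FF_p]$. We therefore take $q=p$ and allow $X$ to be geometrically disconnected. We extend scalars to $\CC_p$, with ring of integers $\OO$ and $v(p)=1$, and fix compatible rational powers of $p$. Throughout, $k$ is large and implied constants depend only on $E$. The letter $\eta$ denotes a small positive constant depending only on $E$, which we decrease when necessary.

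By (H), the map from $X$ to the compactified moduli stack of elliptic curves is tamely ramified, and it is \'etale at the $s=(p-1)w$ supersingular points. Lift each non-cuspidal branch point to its canonical lift. By the theory of tame covers \cite[XIII]{sga}, applied equivariantly after adding a level $3$ structure, the map lifts uniquely to a curve $\X/\ZZ_p$, with the same ramification along these points and the cusp.

Let $\Sigma$ consist of the supersingular points and the non-cuspidal ramification points of $X_{\overline\FF_p}$. We call the latter \emph{ramified}. If $e$ is the ramification index at $x\in\Sigma$, then $R=\sum_{x}(e-1)$. Put
\[
(\delta,k_x,l_x)=
\begin{cases}
(p+1,\;k,\;-\lfloor k/(p-1)\rfloor)&\text{if $x$ is supersingular,}\\
(p-1,\;0,\;0)&\text{if $x$ is ramified,}
\end{cases}
\]
and $d=e\delta$. Let $r$ be the remainder of $k$ modulo $p-1$. For $l\in\ZZ$ we define the \emph{height} of $(x,l)$ and an exponent $D(x,l)$ by
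\[
\hgt(x,l)=\frac{l-l_x}{d},\qquad D(x,l)=\frac{(p-1)l+k_x}{d}.
\]
Thus $D-(p-1)\hgt$ equals $r/(p+1)$ at supersingular points and $0$ at ramified points.

Let $X^\circ$ be the complement of $\Sigma$ and the cusps. By \'etaleness, the quotient by the canonical subgroup induces a lift $\varphi$ of Frobenius on the tube of $X^\circ$. Pullback along the dual isogeny gives an isomorphism $\chi\colon\omega\to\varphi^*\omega$. On sections of $\Omega^1\otimes\omega^k$ we put $U=\Tr_\varphi\circ\chi^k$.

Choose a parameter $y$ and a frame $\omega_x$ on the residue disc of each $x\in\Sigma$, and define the coefficients of a section $f$ by
\[
f=\sum_{l\in\ZZ}p^{\hgt(x,l)}f_{x,l}\;y^{-l}\,\frac{dy}{y}\,\omega_x^k .
\]
We write $x'$ for the image of $x$ under Frobenius and $y'$ for its parameter. A binomial coefficient is zero unless its lower entry is a non-negative integer.

\begin{prop}\label{prop:local}
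The parameters and frames can be chosen so that
\begin{equation}\label{eq:local}
(Uf)_{x',l}=p^{D(x,l)}\sum_{l'}\binom{l/e}{(pl+k_x-l')/d}\tilde f_{x,l'},
\end{equation}
where
\begin{equation}\label{eq:tilde}
\sum_{l'}\tilde f_{x,l'}z^{-l'}=u\,(1+g_2)\sum_lf_{x,l}\,\tau^l(1+g_1)^l z^{-l}.
\end{equation}
Here $u\in\OO^\times$, and $\tau$ is a root of unity of order prime to $p$ which does not depend on $k$. The $g_i$ are Laurent series in $z^e$ whose coefficient of $z^n$ has valuation at least $\eta(1+|n|)$.
\end{prop}

\begin{proof}
Put $\pi=p^{1/d}$. We claim that on a thin annulus around the circle $|y|=|\pi|$ there is a coordinate $z=\tau\pi^{-1}y(1+g_3)$ such that, for $|z|>1$,
\[
\varphi^*y'=(\pi z)^p(1+z^{-d})^{1/e},\qquad \chi^k=u\,(\pi z)^{k_x}(1+g_4),
\]
where $g_3,g_4$ are functions of $y^e$ of norm at most $p^{-\eta}$. Granting this, let $\tilde f$ be the expansion of $\pi^{l_x}(\pi z)^{-k_x}\chi^kf$ in the forms $z^{-l'}dz/z$. This gives \eqref{eq:tilde}. The identity $\operatorname{Res}(y'^{\,l}\,Uf)=\operatorname{Res}((\varphi^*y')^l\chi^kf)$ gives \eqref{eq:local}. It suffices to prove the formula for $\varphi^*y'$ up to a constant unit, which we absorb in $y'$.

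Let $x$ be supersingular. By \cite[13.4.7]{km} and regularity, the deformation ring of its $p$-isogeny is $W(\overline\FF_p)[\![y,y']\!]/(f_1f_2-p\cdot\text{unit})$. Here $f_1=y'-h_1(y^p)$ and $f_2=y-h_2(y'^{\,p})$, where the $h_i$ are power series without constant term and with unit linear term. The element $\chi$ divides $p$. It is generically a unit on the branch $f_1=0$ and it vanishes on the branch $f_2=0$. Hence it is a unit times $f_2$, which gives the formula for $\chi^k$.

Solving the equation for $y'$ near the circle gives $\varphi^*y'=c_1y^p+c_2p/y+(\text{smaller terms})$ with units $c_1,c_2$. For a suitable $z_0=\tau y/\pi$ this is a constant unit times $\pi^p(z_0^p+z_0^{-1}+g_5)$ with $|g_5|<1$. For $z=z_0(1+g_3)$, the equation $z^p+z^{-1}=z_0^p+z_0^{-1}+g_5$ reads
\[
g_3=-z_0g_5+\frac{g_3^2}{1+g_3}+z_0^{p+1}\big((1+g_3)^p-1\big).
\]
On a thin annulus it is solved by the contraction principle.

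Let $x$ be ramified. In compatible Serre--Tate coordinates, $\varphi$ is the $p$-th power map of $\widehat{\mathbb G}_m$, see \cite{katzst}. This group is isomorphic to the Lubin--Tate group of $T^p+pT$. Take $y'^{\,e}$ to be a Lubin--Tate coordinate on the deformation space at $x'$, and pull the frames back from the deformation spaces. Then $\varphi^*y'^{\,e}=T^p+pT$, where $T$ is $y^e$ times a unit power series in $y^e$. Moreover $\chi$ is a unit power series in $y^e$. We take $\pi z=T^{1/e}$.
\end{proof}

At a cusp we may take $y$ to be a root of the Tate parameter, and then $\varphi^*y'$ is a root of unity times $y^p$. These formulae show that $\varphi$ and $\chi$ are overconvergent. Let $W$ be the space of overconvergent sections of $\Omega^1\otimes\omega^k$ which have at most logarithmic poles at the cusps and satisfy $f_{x,l}=0$ whenever $x$ is ramified, $l\geq0$ and $e\mid l$.

\begin{prop}\label{prop:spectrum}
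The space $W$ is stable under $U$. The slopes less than $k+1$ of $U$ on $W$ are those of $L(\Sym^kE,t)$, together with $c$ slopes $0$ and $(k+1)s$ slopes $k/2$.
\end{prop}

\begin{proof}
We follow Dwork \cite{dwork}. For $\kappa\in\ZZ$ let $\mathcal D_\kappa(t)$ be the characteristic series of $U$ on all overconvergent sections of $\Omega^1\otimes\omega^\kappa$ over $X^\circ$. Its slopes are non-negative. Let $\psi$ be the unit root character. Monsky's trace formula \cite{monsky}, in the form of \cite{wan00}, states that $L(X^\circ,\psi^\kappa,t)$ is $\mathcal D_\kappa(t)$ divided by the characteristic series of $\Tr_\varphi\circ\chi^\kappa$ on sections of $\omega^\kappa$. By the Kodaira--Spencer isomorphism on $X^\circ$, the latter is $\mathcal D_{\kappa-2}(pt)$. Therefore
\[
L(X^\circ,\Sym^kE,t)=\prod_{j=0}^kL(X^\circ,\psi^{k-2j},p^jt)=\frac{\mathcal D_k(t)}{\mathcal D_{-k-2}(p^{k+1}t)}.
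\]
The left side is $L(\Sym^kE,t)$ times the inverse Euler factors of the removed points. A cusp contributes the slope $0$, a supersingular point contributes $k+1$ slopes $k/2$, and a ramified point contributes $0,1,\dots,k$.

Poles of higher order at the cusps do not contribute to $\mathcal D_k$, because $U$ divides their logarithmic order by $p$. By Proposition~\ref{prop:local}, $U$ acts on the coefficients at ramified points with $l\ge0$ and $e\mid l$ by a matrix which is triangular in $l$. Its diagonal blocks are $p^{l/e}$ times invertible integral matrices. Thus $W$ is stable, and passing to $W$ removes the slopes $0,1,2,\dots$ once for each ramified point.
\end{proof}

From now on an \emph{index} is a pair $\iota=(x,l)$, with $e\nmid l$ if $x$ is ramified. Let $\mathcal L$ be the twist of $\Omega^1(\log\text{cusps})\otimes\omega^k$ by the divisor $\sum_xl_x[y=0]$. Modulo $p$ it is $\Omega^1(\log\text{cusps})\otimes\omega^r$. Hence $H^1(\mathcal L)=0$, and non-zero sections modulo $p$ vanish to bounded order. So we can choose a set $\I_0$ of supersingular indices of bounded negative height whose Laurent coefficients are integral coordinates on $H^0(\mathcal L)$. By Riemann--Roch,
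\begin{equation}\label{eq:I0}
|\I_0|=(r+1)w+(R+c)/2 .
\end{equation}

Let $\I=\I_0\cup\{\iota:\hgt\iota\geq0\}$. For $\iota\in\I$ there is a unique meromorphic $e_\iota\in W$ whose coefficient is $1$ at $\iota$ and $0$ at the other indices in $\I$. The section $p^{-\hgt\iota}e_\iota$ is integral, so
\begin{equation}\label{eq:basis}
v\big((e_\iota)_{\iota'}\big)\geq\hgt\iota-\hgt\iota'\qquad\text{for all indices }\iota'.
\end{equation}

Let $B$ be the matrix of binomial coefficients in \eqref{eq:local}, with rows and columns labelled by all indices. Let $C$ be the matrix with columns $\tilde e_\iota$, for $\iota\in\I$. By \eqref{eq:tilde} and \eqref{eq:basis} we have $C=C^{\rm loc}+C^{\rm glob}$, where $C^{\rm loc}$ is the matrix of \eqref{eq:tilde} and
\begin{equation}\label{eq:decay}
v(C^{\rm loc}_{\iota',\iota})\geq\eta\,|\hgt\iota'-\hgt\iota|,\qquad
v(C^{\rm glob}_{\iota',\iota})\geq\eta\,(|\hgt\iota'|+|\hgt\iota|),
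\end{equation}
up to a bounded loss in the columns $\I_0$.

After rescaling, the $e_\iota$ form a basis of the Banach subspace of $W$ of any small radius of overconvergence. By \eqref{eq:local} and the integrality of $U$ on the tube of $X^\circ$, the operator $U$ is compact there. Writing $\det(1-tU\mid W)=\sum(-1)^na_nt^n$ and $D(Z)=\sum_{\iota\in Z}D(\iota)$, we obtain
\begin{equation}\label{eq:an}
a_n=\sum_{Z\subset\I,\ |Z|=n}p^{D(Z)}\det(BC)_{Z,Z}.
\end{equation}

\section{Binomial matrices}\label{sec3}

Let $J_m$ be the set of indices with $0\le\hgt<m$. Let $B_m$ be the submatrix of $B$ with rows and columns in $J_m$, and put $\mu_m=\det B_m$. We set
\[
M=\lceil(\log k)^{11}\rceil,\qquad m_*=\lfloor k/(p-1)\rfloor .
\]
An integer $m$ is \emph{admissible} if $M^2\le m\le k/(p^2-1)-M^2$ or if $m=m_*$.

The matrix $B$ is a direct sum of finitely many \emph{blocks}. A block has rows $(x',l)$ with $l=di+a$ and columns $(x,l')$ with $l'=dj+a'$, where $l_x\le a,a'<l_x+d$ and $a'\equiv pa+k_x\bmod d$. Put
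\[
\alpha=a/e,\qquad\beta=(pa+k_x-a')/d,\qquad\gamma=\alpha-\beta,\qquad\eps=\delta-p=\pm1 .
\]
Then $\beta$ is an integer with $0\le\beta<p$. Defining factorials by the Gamma function, the entries of the block are
\[
b_{ij}=\binom{\delta i+\alpha}{pi+\beta-j}=\frac{(\delta i+\alpha)!}{(pi+\beta-j)!\,(\eps i+\gamma+j)!}.
\]
We have $\delta i+\alpha=l/e$. In a ramified block, $\alpha\notin\ZZ$ and $\delta j+p\gamma+\beta=l'/e$. In a supersingular block, $\delta j+p\gamma-\beta=l'-k$ and $\gamma=-m_*+O(1)$.

To avoid poles of the Gamma function, let $B^\theta$ be obtained from $B$ by adding $\theta=p^\Theta$ to $\alpha$ and $\gamma$ in the supersingular blocks. Here $\Theta$ is a large integer, and $B^\theta\to B$ entrywise as $\Theta\to\infty$. All product formulae below refer to $B^\theta$.

Fix a block and an integer $b\geq0$, which will be $0$ or $M$. For $i\geq b$ and $j\geq t\geq pb$ put $\xi_t=-\eps(\gamma+t)$ and
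\begin{gather*}
g_i=\frac{(\delta i+\alpha)!}{(p(i-b)+\beta)!\,(\eps i+\gamma+pb-1)!},\\
T_t=(-1)^{t-pb}\binom{p\xi_t+\beta-pb}{t-pb},\qquad
\Lambda_{tj}=\binom{p\xi_t+\beta-t}{j-t}.
\end{gather*}
The matrix $\Lambda$ is integral and unitriangular.

\begin{lem}\label{lem:cauchy}
\textup{(a)} For $i\geq b$ and $j\geq pb$ we have
\[
b_{ij}=\sum_{t=pb}^j\frac{g_iT_t}{\eps i+\gamma+t}\,\Lambda_{tj}.
\]
\textup{(b)} Let $(f_j)$ be supported on $-2b\le j<pb$, and suppose that $\sum_jb_{ij}f_j=0$ for all integers $i<b$. Then there are constants $r_\xi$ such that
\[
\sum_jb_{ij}f_j=g_i\sum_\xi\frac{r_\xi}{i-\xi}\qquad(i\geq b),
\]
where $\xi$ runs over those numbers $(t-\beta)/p$, $-2b\le t<pb$, which are not integers. Moreover $v(r_\xi)\geq\min_jv(f_j)-O(b)$.
\end{lem}

\begin{proof}
For $j\geq pb$ and for $j<pb$ respectively, $b_{ij}/g_i$ equals
\[
\frac{\prod_{t=pb}^{j-1}(pi+\beta-t)}{\prod_{t=pb}^{j}(\eps i+\gamma+t)}
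\qquad\text{and}\qquad
\frac{\prod_{t=j+1}^{pb-1}(\eps i+\gamma+t)}{\prod_{t=j}^{pb-1}(pi+\beta-t)} .
\]
We expand both in partial fractions with respect to $i$. The first gives (a). The residue of the second at an integer $i_0<b$ is a number independent of $j$ times
\[
\binom{\eps i_0+\gamma+t_0}{t_0-j}=b_{i_0j},\qquad t_0=pi_0+\beta .
\]
So in (b) the integral poles cancel. The denominators of the other residues involve only $p^{O(b)}$ and two factorials of integers of size $O(b)$.
\end{proof}

For finite sets of integers $I\subset[b,\infty)$ and $S\subset[pb,\infty)$, put
\[
\Phi(I,S)=\prod_{i\in I}g_i\prod_{t\in S}T_t\cdot
\frac{\prod_{i<i'}(i'-i)\prod_{t<t'}(t'-t)}{\prod_{i,t}(\eps i+\gamma+t)} .
\]
For $b=0$, Cauchy's formula shows that the block of $B_m^\theta$ has determinant $\pm\Phi([0,m),[0,m))$. This is also a case of \cite[Lemma~3]{kratt}.

Suppose that $I$ and $S$ arise from $[b,m)$ and $[pb,m)$ by adding and removing some elements. Then $\Phi(I,S)/\Phi([b,m),[pb,m))$ is, up to sign, the product of:
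\begin{itemize}
\item a factor $F_i$ or $G_t$ for each added element, and its inverse for each removed element;
\item a factor $(i-i')^{\pm1}$, $(t-t')^{\pm1}$ or $(\eps i+\gamma+t)^{\pm1}$ for each pair of such elements.
\end{itemize}
Write $\langle n\rangle=1/n!$ for $n\geq0$ and $\langle n\rangle=(-1-n)!$ for $n<0$. Collecting the factors that involve $i$ or $t$ gives
\begin{equation}\label{eq:FG}
\begin{aligned}
F_i&=\langle i-m\rangle\,\frac{(\delta i+\alpha)!}{(\eps i+\gamma+m-1)!}\cdot\frac{(i-b)!}{(p(i-b)+\beta)!},\\
G_t&=\langle t-m\rangle\,\frac{(\delta t+p\gamma-\beta-1)!}{(t+\gamma+m-1)!}\cdot\frac{(\gamma+t+b-1)!}{(p(\gamma+t+b)-\beta-1)!}&&(\eps=1),\\
G_t&=\langle t-m\rangle\,\frac{(\gamma+t-m)!}{(\delta t+p\gamma+\beta)!}\cdot\frac{(p(\gamma+t-b)+\beta)!}{(\gamma+t-b)!}&&(\eps=-1).
\end{aligned}
\end{equation}
The last factor in each line is a quotient $(px+n)!/x!$ with $0\le n<p$, or its inverse. When $x$ increases by $1$, this quotient is multiplied by $p$ and by $p-1$ units of the form $px+n'$.

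\begin{prop}\label{prop:inverse}
For admissible $m$ the matrix $B_m$ is invertible, and the entries of $B_m^{-1}$ have valuation at least $-O(\log k)$. The same holds for $B_m^\theta$, uniformly in large $\Theta$.
\end{prop}

\begin{proof}
Take $b=0$. By Lemma~\ref{lem:cauchy}(a) and Cramer's rule, the inverse of a block of $B^\theta_m$ is $\Lambda^{-1}$ times the matrix with entries $\pm1/Y_{it}$, where
\[
Y_{it}=F_iG_t\,(\eps i+\gamma+t),\qquad 0\le i,t<m .
\]
We must show that $v(Y_{it})\le O(\log k)$. In $F_iG_t$, the sums of the arguments of the factorials in the numerator and in the denominator differ by $1$. A product of $n$ consecutive non-zero elements of size $O(k)$ in a coset of $\ZZ$ in $\frac1e\ZZ$ has valuation $n/(p-1)+O(\log k)$. This settles the ramified blocks.

In a supersingular block we use $v(n!)=(n-s_p(n))/(p-1)$, where $s_p$ is the digit sum. For $n=O(k)$, the numbers $\theta+n$ and $p\theta+n$ have digit sum $(p-1)\Theta+O(\log k)$ if $n<0$, and $O(\log k)$ otherwise. Hence $v(Y_{it})=\lambda\Theta+O(\log k)$ with
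\[
\lambda=\big([i+\gamma+m\le0]-[l<0]\big)+\big([t+\gamma+m\le0]-[l'\le k]\big)+[i+\gamma+t=0].
\]
Here brackets denote indicator functions, $\gamma$ is unperturbed, and $l,l'$ correspond to $i,t$.

If $m\neq m_*$, then always $l<0$ and $l'\le k$. If $m=m_*$, then $i+\gamma+m\le0$ forces $i=O(1)$ and hence $l<0$, and likewise for $t$. So both parentheses are at most $0$. If $i+\gamma+t=0$, then $i+\gamma+m$ and $t+\gamma+m$ are positive and $l+l'=k$, so one parenthesis equals $-1$. Thus $\lambda\le0$. Letting $\Theta\to\infty$ gives the statement for $B_m$.
\end{proof}

In particular $\det B^\theta_m$ has valuation $v(\mu_m)$ for large $\Theta$. In a block, the quotient of the determinants of sizes $m+1$ and $m$ is $\pm F_mG_m/(\eps m+\gamma+m)$, with $b=0$. For a supersingular block this is a unit times
\begin{equation}\label{eq:Delta}
\Delta(m)=p^{1-2m-\gamma}\,\frac{(\delta m+\alpha)!\,(\delta m+p\gamma-\beta-1)!}{(2m+\gamma)!\,(2m+\gamma-1)!}.
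\end{equation}

Put $\bar s(n)=s_p(\theta+n)-\frac12(1+(p-1)\Theta)$, so that $\bar s(-1-n)=-\bar s(n)$. Note also that $s_p(p\theta+n)=s_p(\theta+n)+(p-1)[n<0]$. Let $l,l'$ correspond to $i=j=m$. With $\gamma$ unperturbed, we get
\begin{equation}\label{eq:vDelta}
v(\Delta(m))=[l'>k]-\frac{\bar s(l)-\bar s(k-l')-\bar s(2m+\gamma)-\bar s(2m+\gamma-1)}{p-1}.
\end{equation}
If $m$ is admissible or $m=O(M)$, then $l$, $l'-k-1$, $2m+\gamma$ and $2m+\gamma-1$ have the same sign, and so $v(\Delta(m))=O(\log k)$.

\begin{prop}\label{prop:top}
We have $v(\mu_{m_*})=(w+R/2)k+O(\log k)$.
\end{prop}

\begin{proof}
Sum \eqref{eq:vDelta} over $0\le m<m_*$ and over the blocks of one supersingular point. Both $l$ and $l'$ run through $[-m_*,pm_*)$, so the brackets add up to $m_*+O(1)$. The ranges of $l$ and $k-l'$ differ by the shift $r+1$. In each block, $2m+\gamma$ and $2m+\gamma-1$ fill an interval which is symmetric about $0$ up to $O(1)$ elements. So all but $O(1)$ of the terms $\bar s$ cancel. What remains is $O(\log k)$ plus a fixed multiple of $\Theta$. This multiple is zero, since the sum is independent of large $\Theta$. Thus the supersingular points contribute $sm_*+O(\log k)=wk+O(\log k)$.

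In a ramified block, the quotient of consecutive determinants is a unit times
\[
\frac{(l/e)!}{(l'/e)!}\cdot\frac{(p\gamma)!}{\gamma!},\qquad\text{where }\gamma=\frac{a'-a}{d}\in(-1,1).
\]
Take the product over the $(e-1)(p-1)$ blocks of a point. The first factors cancel. Let $x^\flat\in(-1,0)$ be congruent to $x$ modulo $\ZZ$. The numbers $\gamma^\flat$ and $(p\gamma)^\flat$ run through the same multiset. Moreover
\[
v\Big(\frac{(p\gamma)!}{(p\gamma)^\flat!}\Big)-v\Big(\frac{\gamma!}{\gamma^\flat!}\Big)=[\gamma>0],
\]
because $p\gamma+n$ is a unit for $0<|n|<p$. The involution $a\mapsto d-a$ changes the sign of $\gamma$, so $\gamma>0$ for half of the blocks. Hence the ramified points contribute $R(p-1)m_*/2$.
\end{proof}

From now on $\Delta$ denotes the function \eqref{eq:Delta} of one fixed supersingular block, with perturbed parameters $\alpha_0,\gamma_0$.

\section{Coefficients of the characteristic series}\label{sec4}

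Put $Z_m=\I_0\cup J_m$, so that $|Z_m|=|\I_0|+(p-1)Am$. We compare $v(a_n)$ with
\[
V(m,n)=v(\mu_m)+D(Z_m)+(p-1)m\,(n-|Z_m|).
\]
For a finite set $Z\subset\I$ let
\[
\|Z\|=\sum_{\iota\in Z\triangle Z_m}|\hgt\iota-m|=\sum_{\iota\in Z}(\hgt\iota-m)-\sum_{\iota\in Z_m}(\hgt\iota-m).
\]
Each unit interval contains the heights of $O(1)$ indices, so $|Z\triangle Z_m|=O(1+\|Z\|^{1/2})$. A matrix $C'$ with columns in $\I$ is called \emph{decaying} if $v(C'_{\iota',\iota})\geq\eta|\hgt\iota'-\hgt\iota|$, up to a bounded loss in the columns $\I_0$.

\begin{lem}\label{lem:minors}
Let $m$ be admissible and let $C'$ be decaying. Consider a minor of $BC'$ or $B^\theta C'$ whose rows omit $r_1$ elements of $J_m$ and whose columns include $r_2$ indices outside $J_m$. Its valuation is at least $v(\mu_m)-O((r_1+r_2+\log k)\log k)$.
\end{lem}

\begin{proof}
Split the rows of $C'$ into those inside and outside $J_m$. The rows $J_m$ of $BC'$ then equal $B_mC_1$, where $C_1=C'_{\rm in}+B_m^{-1}B_{\rm out}C'_{\rm out}$. Let $\ell$ be the distance from $\hgt\iota$ to the complement of $[0,m)$. By Proposition~\ref{prop:inverse}, the column $\iota$ of $C_1$ has valuation at least $\min(0,\eta\ell-O(\log k))$. These losses add up to $O(\log^2k)$ over $J_m$, and they are $O(\log k)$ for every other column. The other rows of $BC'$ satisfy the same bounds.

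By the Cauchy--Binet formula, our minor is a sum of products of a minor of $B_m$ of corank $r_1$ and a minor formed from $C_1$ and those other rows. By Jacobi's formula, the first factor is $\pm\mu_m$ times a minor of $B_m^{-1}$ of size $r_1$.
\end{proof}

It follows that the term $Z$ in \eqref{eq:an} has valuation at least $V(m,n)+\|Z\|-O(\log^2k)$. Hence, for admissible $m$ and all $n$,
\begin{equation}\label{eq:lower}
v(a_n)\geq V(m,n)+\eta\,(n-|Z_m|)^2-O(\log^2k).
\end{equation}
The functional equation shows that this bound is nearly attained at $m_*$.

\begin{prop}\label{prop:base}
There is an integer $n_0=O(1)$ such that, for $n=|Z_{m_*}|+n_0$,
\[
v(a_n)=V(m_*,n)+O(\log k).
\]
\end{prop}

\begin{proof}
Let $\sigma=k+1$ and let $n$ be the number of slopes $\lambda<\sigma$ of $U$. By \eqref{eq:an}, the slope $0$ has bounded multiplicity. By symmetry, so does the slope $k+1$ of $L(\Sym^kE,t)$. Proposition~\ref{prop:spectrum} now gives $n=A\sigma+O(1)=|Z_{m_*}|+O(1)$ and
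\[
\sigma n-v(a_n)=\sum_{\lambda<\sigma}(\sigma-\lambda)=\frac{d_k\sigma}2+c\sigma+\frac{s\sigma(\sigma+1)}2=\frac{A\sigma^2+(c+s)\sigma}2 .
\]

Since $(p-1)m_*=\sigma+O(1)$, we also have
\[
\sigma n-V(m_*,n)=\sum_{\iota\in\I}\max(0,\sigma-D(\iota))-v(\mu_{m_*})+O(1).
\]
Up to $O(1)$, the set $\I_0$ contributes $|\I_0|\sigma$ to this sum, the other supersingular indices contribute $\frac12(p+1)w\sigma^2-rw\sigma+\frac12s\sigma$, and the ramified indices contribute $\frac12R\sigma^2$. By \eqref{eq:I0} the total is $\frac12(A\sigma^2+(A+c)\sigma)$. As $A-s=2w+R$, the claim follows from Proposition~\ref{prop:top}.
\end{proof}

We now come to the main result of this section. Put $L=\sqrt M\log k$.

\begin{prop}\label{prop:structure}
There are an integer $Q_0=O(1)$ prime to $p$ and polynomials $P_h\in\CC_p[m]$ of degree $O(M^3)$, indexed by integers $h=O(\sqrt M)$, with the following property. Let $m\equiv m_*\bmod Q_0$ be admissible and let $n=|Z_m|+n_0$. Then there is $\nu(m)\in\CC_p$ of valuation $V(m,n)+O(L)$ such that
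\[
v\Big(\frac{a_n}{\nu(m)}-\sum_hP_h(m)\Delta(m)^h\Big)\geq\eta M,
\qquad v\big(P_h(m)\Delta(m)^h\big)\geq\eta h^2-O(L).
\]
\end{prop}

\begin{proof}
Let $Q_0$ be the product of $4(p-1)$ and the orders of the roots of unity $\tau$. All signs and roots of unity below are then constant on the progression $m\equiv m_*\bmod Q_0$. When $m$ varies, we keep fixed the positions of indices of height near $m$ relative to $m$. We call a number \emph{negligible} if its valuation is at least $V(m,n)+\eta M$.

The terms of \eqref{eq:an} with $\|Z\|>M$ are negligible. Every other $Z$ contains all indices of $\I$ of height less than $m-M$, and none of height greater than $m+M$.

\emph{Step 1: separating the two ends.} Let $\mathcal B$ be the set of indices with $m_0\le\hgt<m-M$, where $m_0$ is a large constant. By \eqref{eq:tilde} and \eqref{eq:decay}, $C_{\mathcal B,\mathcal B}$ is the product of $1+Y$ and the diagonal matrix of the units $u\tau^l$, where $v(Y_{\iota',\iota})\geq\eta(1+|\hgt\iota'-\hgt\iota|)$. Multiply the columns $\mathcal B$ of $C$ by $C_{\mathcal B,\mathcal B}^{-1}$, and use them to clear the rows $\mathcal B$ in all other columns. These operations are unimodular over $\OO$. They multiply each $\det(BC)_{Z,Z}$ by one and the same unit.

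Expand $(1+Y)^{-1}$ as a geometric series, and $(1+g_1)^l$ as $\sum_t\binom ltg_1^t$. Each new entry becomes a sum over paths. The valuation of a term grows at least linearly in its number of factors $Y$, in the distance travelled by the path, and in its degree in $l$. Discarding the terms of valuation at least $\eta M$, we obtain a decaying matrix $C'$ with the following properties.
\begin{itemize}
\item[(i)] The columns of height less than $pM$ do not depend on $m$. They are supported in $-2M\le\hgt<pM$.
\item[(ii)] The columns with $pM\le\hgt<m-2M$ are the corresponding unit vectors.
\item[(iii)] Every other column $(x,l)$ is supported on indices $(x,l')$ of height at least $m-2M$ with $l'\equiv l\bmod e$. Its entries are polynomials in $m$ of degree at most $M$, with values in $\OO$.
\end{itemize}

\emph{Step 2: relations between the low rows.} Since $U$ preserves $W$, we have $Ue_\iota=\sum_{\iota'\in\I}(Ue_\iota)_{\iota'}e_{\iota'}$. Compare coefficients at an index $\iota''\notin\I$. By \eqref{eq:basis}, the row $\iota''$ of $BC$ is a combination of the rows $\iota'\in\I$, with coefficients of valuation at least $p(\hgt\iota'-\hgt\iota'')-O(1)$. Truncate this relation to $\hgt\iota'<M$. For large $\Theta$, the truncated relation holds for the columns (i) of $B^\theta C'$, up to errors of valuation at least $\eta M$.

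In each block $b_{ij}$ vanishes for $j>pi+\beta$ and equals $1$ for $j=pi+\beta$. So the values of the rows with $-2M\le pi+\beta<pM$ on a column can be prescribed by solving an integral unitriangular system. In this way we change the columns (i) by entries of valuation at least $\eta M$, keeping the values of the rows in $\I$ of height less than $M$ and making the truncated relations exact. The rows with $pi+\beta<-2M$ are zero. The matrix $C'$ is still decaying and satisfies (i)--(iii). Now \emph{every} row of $B^\theta C'$ of height less than $M$ is a combination of the rows in $\I$ of height less than $M$.

So far we have changed each matrix $(BC)_{Z,Z}$ by unimodular column operations and by adding entries of valuation at least $\eta M$. By Lemma~\ref{lem:minors}, its minors of corank $t$ have valuation at least $v(\mu_m)-O(L+t\log k)$. Hence, up to a unit factor and a negligible error, $a_n$ equals
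\[
\sum_{\|Z\|\le M}p^{D(Z)}\det(B^\theta C')_{Z,Z}.
\]

\emph{Step 3: expanding the upper end.} Let $C''$ consist of the columns (i) and of the unit vectors at all heights $\geq pM$. Expanding the columns (iii), we write the last sum as a sum of terms
\begin{equation}\label{eq:terms}
p^{D(Z)}\,c_{Z,Z'}(m)\,\det(B^\theta C'')_{Z,Z'} .
\end{equation}
Here $Z'$ agrees with $Z$ below height $m-2M$, and the two sets have the same number of elements at each point $x$ and in each class modulo $e$. The factor $c_{Z,Z'}$ is a polynomial of degree $O(M^2)$, whose values have valuation at least $\eta\,\big|\|Z'\|-\|Z\|\big|$. By Lemma~\ref{lem:minors}, the term \eqref{eq:terms} has valuation at least
\[
V(m,n)+\eta\,(\|Z\|+\|Z'\|)-O(\log^2k).
\]
So we may also assume that $\|Z'\|\le M$.

Let $h$ be the number of supersingular indices in $Z$ minus their number in $Z_m$. Then $h=O(1+\|Z\|^{1/2})$. Let $a_{n,h}$ be the sum of the remaining terms with given $h$. We have
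\begin{equation}\label{eq:anh}
v(a_{n,h})\geq V(m,n)+\eta h^2-O(\log^2k).
\end{equation}

\emph{Step 4: reduction to Cauchy determinants.} The rows of height less than $M$ vanish on the columns of height at least $pM$. Bring the rows in $\I$ of height less than $M$ into echelon form by unimodular operations on the columns (i). These operations do not depend on $m$. Then $\det(B^\theta C'')_{Z,Z'}$ is a constant of valuation at least $-O(1)$ times a smaller determinant. Its rows are the elements of $Z$ of height at least $M$. Its columns come from the unit vectors in $Z'$ of height at least $pM$ and from $O(M)$ fixed vectors.

By Step 2, these fixed vectors are killed by every row of $B^\theta$ of height less than $M$. The same is then true of their components in the blocks. We apply Lemma~\ref{lem:cauchy} with $b=M$, using (b) for these components and (a) for the unit vectors. By multilinearity and Cauchy's formula, $\det(B^\theta C'')_{Z,Z'}$ is a linear combination of products, over the blocks, of expressions
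\begin{equation}\label{eq:product}
\Phi(I,S)\prod_{\xi\in\Xi}\frac{\prod_{t\in S}(\xi-\xi_t)}{\prod_{i\in I}(i-\xi)} .
\end{equation}
Here $\Xi$ is a fixed set of $O(M)$ numbers of valuation $-1$. The coefficients of the combination are constants of valuation at least $-O(M^2)$ times minors of $\Lambda$. These minors are polynomials in $m$ of degree $O(M)$ with integral values.

As $\Lambda$ is triangular, passing from $Z'$ to the sets $S$ does not increase $\|\cdot\|$. Thus $I$ and $S$ differ from $[M,m)$ and $[pM,m)$ in $O(\sqrt M)$ elements, all within $O(M)$ of $m$. The same computation, applied to $B^\theta_m$, shows that $\det B_m^\theta$ is a constant times one such product, with $I=[M,m)$ and $S=[pM,m)$.

\emph{Step 5: dependence on $m$.} Call a function on our progression \emph{slow} if it has the form $\sum_{t\geq0}p^tf_t(m)$, where $f_t$ is a $\ZZ_p$-valued polynomial of degree at most $2t$ and $f_0$ is a unit. Slow functions form a group under multiplication. For $u\in\ZZ_p^\times$, the functions $u\pm pm$ and $\prod_{0\le i<m}(u\pm pi)$ are slow. Indeed $u^{Q_0}\equiv1\bmod p$, and the $t$-th elementary symmetric function of $0,\dots,m-1$ is a polynomial of degree $2t$. Hence the product over $\Xi$ in \eqref{eq:product} is a constant times a slow function. The last factor in each line of \eqref{eq:FG} is a constant times $p^{\pm m}$ times a slow function.

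Divide a product of expressions \eqref{eq:product} by $\det B^\theta_m$ and apply \eqref{eq:FG}. The supersingular factors $F_i$ have total exponent $h$, and so do the supersingular factors $G_t$. The arguments of their other factorials are constant or differ from those in \eqref{eq:Delta} by integers of size $O(M)$. At a ramified point, the factors $p^{-m}(l/e)!$ and $p^m/(l'/e)!$ have the same total exponent in each class modulo $e$, so they cancel up to linear factors. Therefore the quotient has the form
\begin{equation}\label{eq:shape}
c_0\cdot\Delta(m)^h\cdot(\text{slow})\cdot\prod_{\ell}\prod_{|t|\le c_1M}(\ell(m)+t)^{e_{\ell,t}},
\qquad e_{\ell,t}=O(\sqrt M).
\end{equation}
Here $c_1=O(1)$, and $\ell(m)$ runs over $(p+1)m+\alpha_0$, $(p+1)m+p\gamma_0$, $2m+\gamma_0$ and the forms $dm$ of the ramified points. The bound on $e_{\ell,t}$ holds because each added or removed element accounts for a given linear factor only $O(1)$ times, the pair factors included.

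The identity \eqref{eq:shape} holds for all $m\geq2pM$ in the progression. For $m=O(M)$, both \eqref{eq:product} and $\det B^\theta_m$ are products of $O(M^2)$ numbers of valuation $O(\log k)$. So $v(c_0)=O(M^2\log k)$.

Let $Q(m)=\prod_\ell\prod_{|t|\le c_1M}(\ell(m)+t)^{e_0}$, with $e_0=O(\sqrt M)$, be a common denominator for all the expressions \eqref{eq:shape}. For admissible $m$, each $\ell(m)+t$ is congruent modulo $\theta$ to a non-zero integer of size $O(k)$. Since $t$ runs through consecutive integers, $v(Q(m))=q_0+O(L)$ with $q_0$ independent of $m$.

Now truncate each slow function after the term $p^{M^3}$. Up to an error of valuation at least $V(m,n)+M^3/2$, we obtain
\[
a_{n,h}=\frac{p^{\,q_0+D(Z_m)+(p-1)mn_0}\det B_m^\theta}{Q(m)}\;P_h(m)\Delta(m)^h
\]
with a polynomial $P_h$ of degree $O(M^3)$. Let $\nu(m)$ be the fraction on the right times the unit from Step 1. The first estimate follows, and the second follows from \eqref{eq:anh}.
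\end{proof}

\section{Counting slopes}\label{sec5}

If $R=0$, only one $h$ occurs in Proposition~\ref{prop:structure}, and polynomial interpolation transports Proposition~\ref{prop:base} to small $m$. In general we must also exclude cancellation between the powers of $\Delta(m)$.

\begin{prop}\label{prop:good}
Every set of $M^8$ consecutive admissible integers contains an $m$ such that $v(a_n)\le V(m,n)+M$ for $n=|Z_m|+n_0$.
\end{prop}

\begin{proof}
Put $\mathcal F_m(T)=\sum_hP_h(m)T^h$. If the statement fails on an interval, then $v(\mathcal F_m(\Delta(m)))\geq\eta M$ for all $m\equiv m_*\bmod Q_0$ in that interval.

By Propositions~\ref{prop:base} and \ref{prop:structure}, there is an $h_0$ with $v(P_{h_0}(m_*))\le O(L)$. If a polynomial has degree less than $p^a$, then the subset of $\ZZ_p$ where its absolute value is maximal is a union of classes modulo $p^a$. This follows from its Mahler expansion and Lucas's theorem. So $v(P_{h_0})\le O(L)$ on a class of modulus $O(M^3)$.

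The non-zero $P_h$ have $O(M^{7/2})$ roots in total. We pass to a subclass whose disc in $\CC_p$ contains none of them, and then shrink it once more. This gives a closed disc $\mathbb D$, centred at an integer and of radius $p^{-a}$ with $p^a=O(M^{13/2})$, on which each $P_h$ is a constant times a function congruent to $1$ modulo $p$. Hence, for $m\in\mathbb D$, the Newton polygon of $\mathcal F_m$ does not depend on $m$. Neither do the reductions of its roots, once these are rescaled to units.

Put $H=Q_0p^a$. By \eqref{eq:Delta}, $\rho(m)=\Delta(m+H)/\Delta(m)$ is a rational function of $m$. Its numerator has $2(p+1)Q_0$ zeros in $\mathbb D$ and its denominator has $4Q_0$, all in $\ZZ_p$. Choose an integer $t$ with $a<t\le a+O(1)$ which is not the valuation of a difference of two of these points. Since $2(p+1)\ne4$, one of the points, say $m_1$, has the property that $\rho$ has total order $e_1\neq0$ in the disc $v(m-m_1)>t$. On the circle $\mathbb S=\{v(m-m_1)=t\}$, the function $\rho$ is a constant times $(m-m_1)^{e_1}$ times a function with reduction $1$.

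There are at least $\eta M^{3/2}$ integers $m\in\mathbb S$ with $m\equiv m_*\bmod Q_0$ such that $m$ and $m+H$ lie in our interval. Since $v(\Delta(m))=O(\log k)$, at least $M$ of them share one value $\lambda=v(\Delta(m))$. We call these integers \emph{nodes}. They also share one value $\lambda'=v(\Delta(m+H))$.

At a node, the minimum of $v(P_h(m)\Delta(m)^h)$ over $h$ is at most $O(L)$. By Proposition~\ref{prop:structure} it is attained only for $h=O(\sqrt L)$. So $\mathcal F_m$ has $O(\sqrt L)$ roots $T$ of valuation $\lambda$. Now $v(\mathcal F_m(\Delta(m)))$ equals that minimum plus $\sum_Tv(1-T/\Delta(m))$. Hence one of these roots satisfies $v(1-T/\Delta(m))\geq\eta M/\sqrt L$. The same holds for the roots $T'$ of $\mathcal F_{m+H}$ of valuation $\lambda'$. Therefore the function
\[
\Psi(m)=\prod_{T,T'}\big(1-\rho(m)T/T'\big)
\]
has valuation at least $\eta M/\sqrt L$ at every node.

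Since the Newton polygons are constant, Hensel's lemma shows that the slope factors of $\mathcal F_m$ are analytic on $\mathbb D$. So $\Psi$ is analytic on $\mathbb S$ and bounded by $1$. In the coordinate $y=(m-m_1)/p^t$, its reduction is a product of $O(L)$ factors $1-c'y^{e_1}$ with constants $c'$. By Weierstrass preparation, $\Psi$ is a unit times a monic polynomial in $y$ of degree $O(L)$. Differences of nodes have valuation at most $\log_pk$, so each root of this polynomial is closer than that to at most one node. As $L=o(M)$, some node has $v(\Psi)=O(L\log k)$. This gives
\[
M=O(L^{3/2}\log k)=O\big(M^{3/4}(\log k)^{5/2}\big),
\]
which contradicts $M\geq(\log k)^{11}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m$ be as in Proposition~\ref{prop:good} and put $\sigma=(p-1)m$. Let $n'$ be the number of slopes of $U$ less than $\sigma$. Then $n=n'$ minimizes $v(a_n)-\sigma n$, whereas $V(m,n)-\sigma n$ is independent of $n$. Hence $v(a_{n'})\le V(m,n')+M$, and \eqref{eq:lower} gives
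\[
n'=|Z_m|+O(\sqrt M)=A\sigma+O(\sqrt M).
\]
Since $\sigma<k/2$, Proposition~\ref{prop:spectrum} shows that $N_k(\sigma)=n'-c$.

Such values of $\sigma$ cut $[0,k/(p+1)]$ into intervals of length $O(M^8)$. By monotonicity of $N_k$, this proves the theorem, except for the upper bound in the last interval. For that bound take the largest admissible $m$, and let $n'$ be the number of slopes of $U$ less than $k/(p+1)=(p-1)m+O(M^2)$. Let $m_2=m-O(M^8)$ be given by Proposition~\ref{prop:good}, and put $\sigma_2=(p-1)m_2$ and $n_2=|Z_{m_2}|+n_0$. The minimizing property of $n'$, together with \eqref{eq:lower} at $m_2$, gives
\[
\eta\,(n'-|Z_{m_2}|)^2\le\Big(\frac k{p+1}-\sigma_2\Big)(n'-n_2)+O(M).
\]
So $n'=|Z_{m_2}|+O(M^8)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scholl}]
The group $\Gamma'$ is torsion free and all its cusps are regular. So at all but finitely many primes, the universal elliptic curve over $X(\Gamma')$ reduces to a semistable curve $E$ whose Kodaira--Spencer map is an isomorphism. Then $R=0$, and (H) holds by Igusa's theorem on the zeros of the Hasse invariant. The order of $G$ divides $24$, and its action lifts to $\X$ and commutes with $U$.

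Let $\epsilon$ be the projector onto the $G$-invariants, and let $1/a$ be the order of the image of $G$ in $\operatorname{Aut}(X)$. Apply the trace formula to the twists of $(X,E)$ by elements of $G$ over all finite extensions of $\FF_p$. This shows that Proposition~\ref{prop:spectrum} holds equivariantly. Hence the slopes less than $k/2$ of $U$ on $\epsilon W$ are those of Scholl's representation, apart from $O(1)$ slopes $0$.

Choose the parameters $y$ to vanish at the zeros of the Eisenstein series $E_{p-1}$. Then the span $W_m$ of the $e_\iota$ with $\iota\in Z_m$ is the space of sections of a $G$-equivariant line bundle. By Riemann--Roch on $\X/G$, we have $\dim\epsilon W_m=a|Z_m|+O(1)$. The norm $\max_\iota|f_\iota|$, taken over all indices, is $G$-invariant. By \eqref{eq:basis} it agrees up to a bounded factor with the maximum over $\I$. By \eqref{eq:local}, $U$ differs from an operator with image in $W_m$ by an operator of norm $O(p^{-(p-1)m})$.

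It follows that $\epsilon U$ has at most $aA\sigma+O(1)$ elementary divisors of valuation less than $\sigma$, and that all of them have valuation at least $-O(1)$. The Newton polygon lies above the Hodge polygon, so the slopes $\lambda$ on $\epsilon W$ satisfy
\begin{equation}\label{eq:hodge}
\sum_\lambda\max(0,\sigma-\lambda)\le\tfrac12aA\sigma^2+O(\sigma+1).
\end{equation}
The same bound, with $1-a$ in place of $a$, holds on $(1-\epsilon)W$. By Theorem~\ref{thm:main}, the two left sides add up to $\frac12A\sigma^2+o(k^2)$ for $\sigma\le k/(p+1)$. So \eqref{eq:hodge} is an equality up to $o(k^2)$ in this range.

The left side of \eqref{eq:hodge} is convex in $\sigma$, so we may differentiate. For fixed $0<x<1/(p+1)$, there are $aAxk+o(k)$ slopes less than $xk$. Here $A=(p+1)w$, the total number of slopes is $2awk+O(1)$, and the slopes are symmetric about $(k+1)/2$. The theorem follows.
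\end{proof}

\section{Examples and observations}\label{sec6}

\begin{ex}
Let $X$ be any finite cover of $X_1(N)_{\FF_q}$, with $N\geq5$ and $p\nmid6N$, which is \'etale outside the cusps and tame at the cusps. Then $R=0$ and (H) holds. By Theorem~\ref{thm:main}, all but $O((\log k)^{88})$ of the $d_k/2$ smallest slopes are at most $k/(p+1)$, and the $i$-th of those is $i/((p+1)w)+O((\log k)^{88})$. For $X=X_1(N)$ this requires no hypothesis on the residual representations.
\end{ex}

\begin{ex}
Let $X=\mathbb P^1$, and suppose that $E$ satisfies (H) and has only singular fibres of type $I_1$. Then $c=12w$ and $R=10w-2$. The slopes below $k/(p+1)$ are evenly spread, with density $(p+11)w-2$.
\end{ex}

For $R>0$, Theorem~\ref{thm:main} shows that there are $R\frac{p-1}{p+1}k+o(k)$ slopes between $k/(p+1)$ and $pk/(p+1)$. This is the number one finds if ramification adds slopes of constant density $R$ on the whole interval $[0,k+1]$. We therefore expect the following.

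\begin{con}
Under \textup{(H)}, uniformly in $0\le\sigma\le k/2$,
\[
N_k(\sigma)=w\min\big((p+1)\sigma,\,k\big)+R\sigma+o(k).
\]
\end{con}

Our argument does not reach the middle range. There the dominant minors use the supersingular indices only up to height about $k/(p^2-1)$, while the ramified indices go further. The functional equation gives no value of $a_n$ in this family from which to interpolate.

\end{document}
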